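\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\EE}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Central limit theorems for random polytopes in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a central limit theorem for the volume of the convex hull of $n$ random points in a convex body $K\subset\R^d$ which is uniform over both $K$ and $d$, in the range $d^C\leq n\leq e^{c\sqrt d}$. The rate of convergence is $n^{-1/2+\epsilon}$ and the relative variance is $n^{-1\pm\epsilon}$. The variance estimate fails for a cone just above this range. We identify the intensity measure of the facets with a log-concave density on $\R^d$, and reduce the main estimates to the translation invariance of Lebesgue measure.
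\end{abstract}

\section{Introduction}

Let $\mu$ be a probability measure on $\R^d$ with a log-concave density. The main example is the uniform measure on a convex body $K$. Let $X_1,\ldots,X_n$ be independent points with law $\mu$, and let $V$ be the volume of their convex hull. We measure the distance of $V$ from normality by
\[
\Delta(V)=\sup_x\left|P\left(\frac{V-\E V}{\sqrt{\Var V}}\leq x\right)-\Phi(x)\right|,
\]
where $\Phi$ is the standard normal distribution function. In the plane, Pardon showed that the shape of $K$ is irrelevant to the central limit theorem.

\begin{theorem}[\cite{pardon1,pardon2}]\label{planar}
For $d=2$, we have $\Delta(V)\to0$ as $n\to\infty$, uniformly over all convex bodies $K$.
\end{theorem}

Th\"ale \cite{thale} has since obtained a uniform Berry--Esseen bound in the plane. In a fixed dimension $d\geq3$, there are central limit theorems for smooth bodies \cite{reitzner,vu}, for Poisson samples in polytopes \cite{br}, and for Gaussian samples \cite{bv}. None of these is uniform in $d$. When $d\to\infty$, the published central limit theorems that we know of concern random simplices and related determinants, for special classes of distributions \cite{agetal,gkt,ght}. For a general convex body and $n\leq e^{\sqrt d}$, the theory begun by Dafnis, Giannopoulos and Tsolomitis \cite{dgt,ghts} determines $V^{1/d}$ up to a constant factor, and hence $V$ up to a factor $C^d$.

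Our goal is to determine the fluctuations of $V$ in high dimensions, for every convex body.

\begin{theorem}\label{clt}
For every $\epsilon>0$ there are $c,C>0$ such that, for all $d\geq2$, all log-concave $\mu$ on $\R^d$, and all $n$ with $d^C\leq n\leq e^{c\sqrt d}$,
\begin{equation}
\Delta(V)\leq n^{-1/2+\epsilon}.
\end{equation}
\end{theorem}

\begin{theorem}\label{var}
In the situation of Theorem \ref{clt}, we also have
\begin{equation}
n^{-1-\epsilon}\leq\frac{\Var V}{(\E V)^2}\leq n^{-1+\epsilon}.
\end{equation}
\end{theorem}

The upper limit on $n$ in Theorem \ref{var} has the correct order, even among convex bodies.

\begin{theorem}\label{cone}
Let $K\subset\R^d$ be a cone over a Euclidean ball. If $\log n/\sqrt d\to\infty$ and $\log n/d\to0$, then
\begin{equation}
\frac{\Var V}{(\E V)^2}\geq n^{-1/2-o(1)}.
\end{equation}
\end{theorem}

In the range of Theorem \ref{clt}, all $n$ points are vertices with high probability, so we do not discuss the number of vertices.

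In fixed dimension, one proves normality by cutting the boundary of the polytope into many nearly independent pieces. The constants in such arguments are at least exponential in $d$, and we have far fewer than $2^d$ points. We show instead that $V$ is close to a sum of functions of the individual points. For this we need to know that one given point sees a fraction at most $n^{-1+\epsilon}$ of the boundary, and that two given points together see a fraction at most $n^{-2+\epsilon}$.

As in \cite{pardon2}, we work from integral geometric expressions for the first two moments. If a halfspace is described by the first moment of $\mu$ over it, then the facets, weighted by volume, have a log-concave intensity on $\R^d$. On the set of facets visible from $x$, a translation in the direction $-x$ multiplies this intensity by almost $n$. That set must therefore have small mass. The resulting expression for $\E V$ is the lift zonoid identity of Aiger \cite{aiger} and of Pafis and Tziotziou \cite[Proposition 3.2]{pt}, and the intensity of the facet normals is a moment measure in the sense of \cite{cek}. The translation argument, and its extension to pairs of facets with common vertices, appear to be new.

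We do not treat $n<d^C$, and we do not know whether normality persists for all $n>e^{c\sqrt d}$. In particular, our results say nothing about the conjecture in \cite{pardon2} that Theorem \ref{planar} holds in each fixed dimension.

\section{Notation and definitions}

Put $L=\log n$ and $t=\sqrt{2L}$. By affine invariance we assume that $\mu$ is isotropic (centered, with identity covariance). To prove Theorems \ref{clt} and \ref{var}, it suffices to prove them with $o(1)$ in place of $\epsilon$ along an arbitrary sequence $(d,n,\mu)$ with
\begin{equation}\label{regime}
L/\log d\to\infty,\qquad L/\sqrt d\to0.
\end{equation}
Until Section \ref{conesec} we assume (\ref{regime}), and inequalities are asserted for all sufficiently late members of the sequence. A quantity is \emph{negligible} if it is $O(n^{-m})$ for every fixed $m$. Thus $e^{-c\sqrt d}$ is negligible, while $d^C=n^{o(1)}$. The letters $c,C$ denote positive absolute constants.

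We write $X$ for a point with law $\mu$, $B$ for the unit ball, and $|\cdot|$ for both volume and Euclidean norm. For $S\subset\R^k$ we put $W(S)=\E\sup_{y\in S}\ip Gy$, where $G$ is standard Gaussian. We use the following known facts about a log-concave random vector $Y$ in $\R^k$; see \cite{bgvv} for those without a reference.

\begin{enumerate}
\item[(F1)] For a seminorm $N$ and $p\geq2$, $\|N(Y)\|_p\leq Cp\|N(Y)\|_2$. If $k=1$, then $P(Y>\E Y)\geq1/e$ and $P(|Y|\leq a\|Y\|_2)\leq Ca$. If $Y$ is centered with density $f$, then $f(0)\geq e^{-k}\sup f$.
\item[(F2)] (Paouris' inequality, in the form \cite{short}.) For $p\geq1$,
\[
(\E|Y|^p)^{1/p}\leq C\Big(\E|Y|+\sup_{|\theta|=1}\|\ip\theta Y\|_p\Big).
\]
\item[(F3)] (Thin shell \cite{gm}.) If $k\leq d$ and $\E YY^T\preceq CI$, then for fixed $\delta>0$ the probability that $||Y|^2-\E|Y|^2|>\delta d$ is $O(e^{-c_\delta\sqrt d})$, hence negligible. This follows from the isotropic case in $\R^d$ by centering and adding an independent Gaussian vector.
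\item[(F4)] (Slicing \cite{kl}.) If $Y$ is isotropic, its density is at most $C^k$.
\item[(F5)] (Urysohn.) $|S|^{1/k}\leq CW(S)/k$. (Blaschke--Santal\'o.) A convex body $S\subset\R^d$ with centroid $0$ has $|S||S^\circ|\leq|B|^2$.
\end{enumerate}

\begin{definition}
For $u\in\R^d$, let $H_u=\{x:\ip ux>1\}$ and $s=s(u)=\mu(H_u)$. Suppose $s>0$. We let $A=A(u)$ be the density of $\ip uX$ at $1$, and put $\beta=\beta(u)=A/s$. We let $\mu_u$ and $\sigma_u$ be the laws of $X$ conditioned on $H_u$ and on $\partial H_u$ respectively. Finally,
\[
\Sigma_u=\int xx^T\,d\sigma_u,\qquad\|x\|_u^2=x^T\Sigma_u^{-1}x.
\]
\end{definition}

Both $\mu_u$ and $\sigma_u$ are log-concave. The function $-\log P(\ip uX>a)$ is convex in $a$ and is at most $1$ at $a=0$, so
\begin{equation}\label{hazard}
\beta\geq\log(1/s)-1.
\end{equation}

\begin{definition}
Let $\varphi(u)=\E(\ip uX-1)_+$, let $\varphi^*$ be its Legendre transform, and let $\omega(u)=\nabla\varphi(u)=\int_{H_u}x\,d\mu$.
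\end{definition}

On $\{s>0\}$, the convex function $\varphi$ is $C^2$, with positive definite Hessian $A\Sigma_u$. Hence $\omega$ is injective there. Its image contains every nonzero interior point of $\{\varphi^*<\infty\}$, and
\[
\varphi^*(\omega(u))=\ip u{\omega(u)}-\varphi(u)=s(u).
\]

\begin{definition}
Let $q_r(\theta)$ be defined by $P(\ip\theta X>q_r(\theta))=r$. Let $M_p=M_p(\mu)$ be the convex body with support function
\begin{equation}\label{support}
\frac1p\int_0^pq_r(\theta)\,dr=\min_a\Big(a+\frac1p\E(\ip\theta X-a)_+\Big).
\end{equation}
\end{definition}

This is the zonoid trimmed region of \cite{km}. It is defined for any measure with a log-concave density, and it commutes with affine maps. For $p<1/e$ the minimum in (\ref{support}) is attained at some $a>0$, which gives $\{\varphi^*\leq p\}=pM_p$. Since $q_{e^{-\ell}}$ is concave in $\ell$ and nonnegative at $\ell=1$,
\begin{equation}\label{nest}
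M_{p'}\subseteq\frac{\log(1/p')-1}{\log(1/p)-1}\,M_p\qquad(p'\leq p<1/e).
\end{equation}
For $p\geq1/n$, H\"older's inequality bounds (\ref{support}) by $e\|\ip\theta X\|_L$. Hence, by (F2),
\begin{equation}\label{width}
W(M_p)\leq C\sqrt L\,(\E|X|^L)^{1/L}\leq C\sqrt{Ld}.
\end{equation}

Our first lemma says that $\mu$ changes slowly near $\partial H_u$. The constant in its last part is sharp, and this will matter.

\begin{lemma}\label{slices}
Suppose $0<s(u)\leq s_0$, where $s_0$ is a small absolute constant.
\begin{enumerate}
\item[(a)] $cs/\beta\leq\varphi(u)\leq s/\beta$ and $\int xx^T\,d\mu_u\preceq C\Sigma_u$.
\end{enumerate}
For each $\delta\in(0,1]$ there is $r=r(\delta)>0$ such that:
\begin{enumerate}
\item[(b)] The slab $\{1<\ip ux<1+r/\beta\}$ has measure at least $rs/2$. The second moment matrix of $\mu$ conditioned on it lies between $(1-\delta)\Sigma_u$ and $(1+\delta)\Sigma_u$.
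\item[(c)] If $\|\zeta\|_u\leq rs$, then
\[
\varphi^*(\omega(u)+\zeta)\leq s+\ip u\zeta+(1+\delta)\frac{\|\zeta\|_u^2}{2A}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $w\in\R^d$, which by continuity we may take not parallel to $u$. Let $f$ be the joint density of $(\ip uX,\ip wX)$, and for $a>-1$ put
\[
d\pi_a(b)=(1+a)f(1+a,(1+a)b)\,db.
\]
The mass $A_a$ of $\pi_a$ is the density of $\ip uX$ at $1+a$. Put $\varrho^2=w^T\Sigma_uw$. Then $\int b^2d\pi_0=A\varrho^2$, and $\int b^4d\pi_0\leq CA\varrho^4$ by (F1). Log-concavity and $f(0)\geq e^{-2}\sup f$ give $f(\lambda y)\geq e^{-2(1-\lambda)}f(y)$ for $0\leq\lambda\leq1$. Therefore
\begin{equation}\label{mono}
\pi_a\leq e^{3a}\pi_0\quad(a\geq0),\qquad\pi_a\geq e^{4a}\pi_0\quad(-\tfrac12\leq a\leq0).
\end{equation}

Recall that $\int_0^\infty A_a\,da=A/\beta$, that $A_a$ is log-concave, and that $\beta$ is large by (\ref{hazard}). It follows that $A_{2/\beta}\leq A/2$, so $A_a\leq Ce^{-c\beta a}A$ for $a\geq0$. Next let $r\leq1/4$ and $0<a\leq r/\beta$. If $A_a=e^{-g}A$ with $g>0$, then $A/\beta\leq2aA+aA/g$, so $g\leq2r$. Together with (\ref{mono}), this shows that
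\begin{equation}\label{close}
\text{the total variation of }\pi_a-\pi_0\text{ is at most }CrA\text{ for }|a|\leq r/\beta,\ a\geq0,
\end{equation}
and that $(\pi_0-\pi_a)_+$ has mass at most $CrA$ for all $|a|\leq r/\beta$.

Part (b) and the lower bound for $\varphi=\int_0^\infty aA_a\,da$ follow from (\ref{mono}), (\ref{close}) and the fourth moment bound. The upper bound for $\varphi$ holds because $P(\ip uX>1+a)\leq se^{-\beta a}$. By Cauchy--Schwarz,
\[
\int_{H_u}\ip wx^2d\mu\leq\int_0^\infty(1+a)^2\big(A_a\cdot Ce^{3a}A\varrho^4\big)^{1/2}da\leq Cs\varrho^2,
\]
which completes (a).

For (c), put $D(w)=\varphi(u+w)-\varphi(u)-\ip w{\omega(u)}$. A direct computation gives
\[
D(w)\geq\int_{-a_0}^{a_0}\int\big((1+a)|b|-|a|\big)_+\mathbf 1_{ab<0}\,d\pi_a(b)\,da
\]
for any $a_0<1$. Suppose $\varrho\leq r/\beta$, and take $a_0=\varrho r^{-1/4}\leq r^{3/4}/\beta$. Replacing $\pi_a$ by $\pi_0$ increases the right side by at most $Ca_0(A\varrho^2)^{1/2}(r^{3/4}A)^{1/2}=Cr^{1/8}A\varrho^2$. After this replacement, the integral is at least
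\[
\tfrac12(1-a_0)^2\int_{|b|\leq a_0}b^2\,d\pi_0\geq\tfrac12(1-C\sqrt r)A\varrho^2.
\]
So for small $r$ we have $D(w)\geq A\varrho^2/(2(1+\delta))$ whenever $\varrho\leq r/\beta$. Now
\[
\varphi^*(\omega(u)+\zeta)=s+\ip u\zeta+\sup_w\big(\ip w\zeta-D(w)\big).
\]
If $\|\zeta\|_u\leq rs/4$, the concave function being maximized vanishes at $0$ and is nonpositive on $\{\varrho=r/\beta\}$. We may thus restrict to $\varrho\leq r/\beta$, and (c) follows after decreasing $r$.
\end{proof}

\begin{definition}
A \emph{facet} is a tuple $F=(x_1,\ldots,x_d)$ of linearly independent points. Let $u_F$ be the vector with $\ip{u_F}{x_i}=1$ for all $i$, and let $v(F)=|\det F|/d!$. For fixed linearly independent $R=(x_1,\ldots,x_k)$, define a measure on the facets extending $R$ by
\[
d\nu_R=\frac{n^{d-k}}{(d-k)!}\,v(F)\,e^{-ns(u_F)}\,d\mu(x_{k+1})\cdots d\mu(x_d).
\]
We write $\nu$ when $k=0$, and let $\EE$ be the total mass of $\nu$. For a set $\HH$ of vectors, $\nu_R(\HH)$ means $\nu_R(u_F\in\HH)$.
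\end{definition}

We will see that $\EE\sim\E V$. Let $[R]$ be the $k$-volume of the parallelepiped spanned by $R$, and let $P_E$ be the projection onto $E=R^\perp$.

\begin{lemma}\label{formula}
Let $\HH\subset\{u:s(u)>0,\ \ip u{x_i}=1\text{ for }i\leq k\}$, and let $\lambda>0$. Then the map $(u,c)\mapsto y=\omega(u)+\frac1n\sum c_ix_i$ is injective on $\HH\times[0,\lambda]^k$, and
\begin{equation}\label{fan}
\nu_R(\HH)=\frac{n^{d-k}[R]}{d!}\int_\HH e^{-ns(u)}\,d\big(P_E\omega(u)\big)=\lambda^{-k}\frac{n^d}{d!}\int_{\HH\times[0,\lambda]^k}e^{-ns(u)}\,dy.
\end{equation}
In particular, $\EE=\frac{n^d}{d!}\int e^{-n\varphi^*(y)}\,dy$. Under $\nu$, conditionally on $u_F=u$, any $k$ vertices of $F$ have density at most
\begin{equation}\label{vertices}
\frac{(d-k)!}{d!}\prod_{i=1}^k\|x_i\|_u^2
\end{equation}
with respect to $\sigma_u^{\otimes k}$.
\end{lemma}

\begin{proof}
Put $J=|\det(P_Ex_{k+1},\ldots,P_Ex_d)|$, so that $|\det F|=[R]J$. The vector $u_F$ is the unique point of a translate of $E$ solving $\ip u{x_i}=1$ for $i>k$, and these equations have Jacobian $J$. By the coarea formula, the image of $J\,d\mu^{\otimes(d-k)}$ under $F\mapsto u_F$ has density
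\[
A^{d-k}\int J^2\,d\sigma_u^{\otimes(d-k)}=(d-k)!\det\big(\nabla^2\varphi(u)|_E\big).
\]
The last determinant is the Jacobian of $u\mapsto P_E\omega(u)$. This map is the gradient of a convex function with positive definite Hessian on $\HH$, so it is injective. This proves (\ref{fan}).

For $k=0$, the same computation shows that the conditional density of $F$ with respect to $\sigma_u^{\otimes d}$ is $(\det F)^2/(d!\det\Sigma_u)$. Its $k$-point marginal is $\frac{(d-k)!}{d!}\det(x_i^T\Sigma_u^{-1}x_j)_{i,j\leq k}$. Hadamard's inequality gives (\ref{vertices}).
\end{proof}

\section{Proofs}

Fix a small $\delta>0$. The absolute constants $C_0,C_1$ in the next definition are chosen in Lemma \ref{regular} and in the proof of Lemma \ref{trunc}; they do not depend on $\delta$.

\begin{definition}
For a facet $F$ with $u=u_F$, let $\kappa(F)$ be the least $\kappa\geq0$ such that
\[
\Big\|\sum_{i\in I}x_i\Big\|_u\leq C_0\sqrt{d\,\#I}+\kappa\qquad\text{for all }I\subseteq\{1,\ldots,d\}.
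\]
We call $F$ \emph{admissible} if $d/C_1\leq ns(u)\leq C_1d$, $\sum|x_i|\leq C_1d^{3/2}$ and $\kappa(F)\leq C_1d$. We call it \emph{regular} if in addition $\kappa(F)=0$, $ns(u)\geq(1-\delta)d$ and $\beta(u)\geq(2-\delta)L$.
\end{definition}

For a $d$-element set $S$ of indices, let $X_S$ be the corresponding facet and $H_S$ its halfspace. Almost surely, the volume of $\conv(0,X_1,\ldots,X_n)$ equals
\[
V^0=\sum_Sv(X_S)\prod_{i\notin S}\mathbf 1(X_i\notin H_S).
\]
Let $V'$ be the same sum restricted to regular $X_S$. Let $D_iV'$ be the change in $V'$ caused by adding $X_i$ to the other points. Theorems \ref{clt} and \ref{var} rest on three lemmas.

\begin{lemma}\label{trunc}
The ratio $\|V-V'\|_2/\EE$ is negligible, and $\E V\sim\EE$.
\end{lemma}

\begin{lemma}\label{diff}
We have
\[
\|\E[D_1V'\mid X_1]\|_3\leq n^{-1+C\delta}\EE,\qquad\|D_1D_2V'\|_2\leq n^{-2+C\delta}\EE.
\]
\end{lemma}

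\begin{lemma}\label{lower}
We have $\Var V\geq c\,\EE^2/(nL^2)$.
\end{lemma}

To combine them, let $E_i$ denote integration over $X_i$. Van Zwet's theorem \cite[Theorem 1.1]{vanzwet} states that a symmetric function $T$ of $n$ independent identically distributed variables, with mean $0$ and variance $1$, satisfies
\[
\Delta(T)\leq Cn^{-1/2}\Big(n^{3/2}\,\E|\E[T\mid X_1]|^3+n^3\,\E\big((1-E_1)(1-E_2)T\big)^2\Big).
\]
Now $\E[V'\mid X_1]$ and $\E[D_1V'\mid X_1]$ differ by a constant, and $(1-E_1)(1-E_2)V'=(1-E_1)(1-E_2)D_1D_2V'$. The three lemmas therefore give $\Delta(V')\leq n^{-1/2+C\delta}$. The Hoeffding decomposition gives
\[
\Var V'\leq n\|\E[D_1V'\mid X_1]\|_2^2+n^2\|D_1D_2V'\|_2^2\leq n^{-1+C\delta}\EE^2.
\]
By Lemmas \ref{trunc} and \ref{lower}, both bounds pass from $V'$ to $V$. Since $\delta$ is arbitrary, Theorems \ref{clt} and \ref{var} follow.

Sections \ref{regsec}--\ref{pairsec} contain the estimates needed for the three lemmas.

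\subsection{Almost all facets are regular}\label{regsec}

\begin{lemma}\label{det}
If $\mu(G)\geq n^{-3}$, then $\det\Cov(X\mid X\in G)\geq e^{-o(d)}$. If $n^{-2}\leq s(u)\leq s_0$, then:
\begin{enumerate}
\item[(a)] $\tr\Sigma_u\leq2d$ and $\det\Sigma_u=e^{o(d)}$.
\item[(b)] If $z$ is the average of $j\in\{1,2\}$ independent points, each with law $\sigma_u$ or $\mu_u$, then $P(\|z\|_u^2>(1+\delta)d/j)$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. Let $E$ be spanned by eigenvectors for the $k=\lceil\epsilon d\rceil$ smallest eigenvalues of the conditional covariance. By (F3), $\E[|P_EX|^2\mid G]\geq(1-o(1))k$. By (F1) and H\"older's inequality, $|\E[X\mid G]|\leq CL=o(\sqrt d)$. So these $k$ eigenvalues have mean at least $1-o(1)$, and all the other eigenvalues are at least $1-o(1)$. By (F4), the conditional density of $P_EX$ is at most $C^kn^3$. So the product of the $k$ smallest eigenvalues is at least $C^{-k}n^{-6}$. As $\epsilon$ is arbitrary, the first claim follows.

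By (F3) we also have $\E[|X|^2\mid G]\leq(1+o(1))d$. Applying both bounds to the slab of Lemma \ref{slices}(b), with arbitrarily small error there, gives (a).

For (b), we have $\int\|x\|_u^2\,d\sigma_u=d$. By Lemma \ref{slices}(b) and Markov's inequality, $\mu_u(\|x\|_u^2\leq(1+\epsilon)d)\geq c_\epsilon>0$. By Lemma \ref{slices}(a), we may apply (F3) in the norm $\|\cdot\|_u$, and so $\int\|x\|_u^2\,d\mu_u\leq(1+o(1))d$. Both laws have mean of norm at most $C$. Thus $\E\|z\|_u^2\leq(1+o(1))d/j$, and (F3) applies to $z$.
\end{proof}

\begin{lemma}\label{volume}
If $d/n\leq p=O(d/n)$, then $|M_p|\geq e^{-o(d)}t^d|B|$.
\end{lemma}

\begin{proof}
Let $\theta$ be uniform on the unit sphere, and put $g_\theta(h)=P(\ip\theta X>h)$. Let $X'$ be an independent copy of $X$. For $t/2\leq h\leq2t$, (F3) gives
\[
\E g_\theta(h)=e^{-h^2/2+o(L)},\qquad\E g_\theta(h)^2\leq P(\ip\theta{X+X'}>2h)=e^{-h^2+o(L)}.
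\]
Fix a small $\epsilon>0$, and put $h=(1-\epsilon)t$ and $h'=(1+\epsilon^2)t$. By the Paley--Zygmund inequality, $g_\theta(h)\geq n^{-(1-\epsilon)^2-o(1)}$ with probability $n^{-o(1)}$. By Markov's inequality, $g_\theta(h')<1/n$ except with probability $n^{-\epsilon^2}$. So both hold on a set of directions of probability $n^{-o(1)}$.

Take such a $\theta$, and take $r\in[(1-1/d)p,p]$. Then $q=q_r(\theta)$ lies in $(h,h')$. By log-concavity, the hazard rate $m=-g_\theta'(q)/r$ satisfies
\[
m\geq\frac{\log(g_\theta(h)/r)}{h'-h}\geq(1-2\epsilon)t.
\]
In the coordinates $u=\theta/q$ we have $A=qrm$, and $A^d\,du=q^{-1}(rm)^{d-1}\,dr\,d\theta$, where $d\theta$ is surface measure. Integrating over these $\theta$ and $r$, and using Lemma \ref{det}(a), we get
\[
p^d|M_p|\geq\int A^d\det\Sigma_u\,du\geq e^{-o(d)}\big((1-2\epsilon)tp\big)^d|B|.\qedhere
\]
\end{proof}

Restricting the integral for $\EE$ to $\{\varphi^*\leq d/n\}$, we conclude that
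\begin{equation}\label{Elower}
\EE\geq cd^{-1/2}|M_{d/n}|\geq e^{-o(d)}t^d|B|\geq(cL/d)^{d/2}.
\end{equation}

\begin{lemma}\label{regular}
There are absolute constants $C_0$ and $\eta>0$ with the following property. Given $C_*$, for all large enough $C_1$ the facets which are not admissible have $\nu$-measure at most $e^{-C_*d}\EE$. Moreover, the integral of $e^{\eta\kappa(F)}d\nu$ over the admissible facets which are not regular is a negligible multiple of $\EE$.
\end{lemma}

\begin{proof}
We treat the conditions in turn.

\emph{The mass.} For $m\geq1$, convexity gives $\{\varphi^*\leq m/n\}\subseteq\frac mnM_{1/n}$. By (\ref{nest}) and (\ref{Elower}),
\[
\nu(m-1\leq ns<m)\leq\frac{m^de^{1-m}}{d!}|M_{1/n}|\leq e^{o(d)}\frac{m^de^{-m}}{d!}\EE.
\]
Summing over $m$ shows that $\nu(ns\notin[d/C_1,C_1d])\leq\frac13e^{-C_*d}\EE$ for large $C_1$, and that $\nu(ns<(1-\delta)d)\leq e^{-c\delta^2d}\EE$. From now on we assume $ns\in[d/C_1,C_1d]$.

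\emph{The vertices.} Condition on $u$. By (\ref{vertices}), Cauchy--Schwarz and (F1), the expected number of $k$-element sets of vertices having a symmetric property $Q$ is at most
\[
\frac{(Cd)^k}{k!}\sigma_u^{\otimes k}(Q)^{1/2}\leq e^{C\sqrt{kd}}\sigma_u^{\otimes k}(Q)^{1/2}.
\]
By Bernstein's inequality, a sum of $k$ independent points from $\sigma_u$ has weak $p$th moments at most $C(k+p)$ in the norm $\|\cdot\|_u$. So by (F2), its norm exceeds $Cp$ with probability at most $e^{-p}$ whenever $p\geq\sqrt{kd}$. For large $C_0$, summing over $k$ gives
\[
\nu(\kappa(F)>\kappa\mid u)\leq e^{-c(\sqrt d+\kappa)}\qquad(\kappa\geq0).
\]
We take $\eta=c/2$. By (F1) and Lemma \ref{det}(a), $|x|/\sqrt d$ is subexponential under $\sigma_u$. So the case $k=d$ shows that $\sum|x_i|>C_1d^{3/2}$ has conditional probability at most $C^de^{-cC_1d}$.

\emph{The hazard rate.} By Lemmas \ref{formula} and \ref{det}(a), the density of $u_F$ under $\nu$ is
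\[
\frac{(ns)^de^{-ns}}{d!}\,\beta^d\det\Sigma_u\leq e^{o(d)}\beta^d.
\]
Let $p=C_1d/n$ and $M=M_p$. Taking $a=1$ in (\ref{support}) and using Lemma \ref{slices}(a), we see that the relevant $u$ lie in $(1+C/L)M^\circ$.

Let $b$ be the centroid of $M^\circ$, and let $\mu'$ be $\mu$ conditioned on $\{\ip bx\geq0\}$. Since $\mu'\leq e\mu$,
\[
M_{ep}(\mu')\subseteq M\cap\{\ip by\geq0\}\subseteq(M^\circ-b)^\circ.
\]
Apply Lemma \ref{volume} to the isotropic image of $\mu'$, and use the first claim of Lemma \ref{det}. This gives $|M_{ep}(\mu')|\geq e^{-o(d)}t^d|B|$. So $|M^\circ|\leq e^{o(d)}t^{-d}|B|$ by (F5). Since $t^2=2L$, (\ref{Elower}) now yields
\[
\nu(\beta<(2-\delta)L)\leq e^{o(d)}\big((2-\delta)L/t\big)^d|B|\leq e^{o(d)}(1-\delta/2)^d\EE.\qedhere
\]
\end{proof}

\subsection{The translation argument}

\begin{lemma}\label{translate}
Fix $R=(x_1,\ldots,x_k)$, a point $z$, and numbers $Z>0$ and $N\leq(C_0+C_1)d$. Let $\HH$ be a set of vectors $u$ with $d/C_1\leq ns(u)\leq C_1d$ and
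\begin{gather*}
\ip u{x_i}=1\ \ (i\leq k),\qquad\Big\|\sum_{i\in I}x_i\Big\|_u\leq N\ \ (I\subseteq\{1,\ldots,k\}),\\
\ip uz\geq1,\qquad\|z\|_u\leq Z.
\end{gather*}
\begin{enumerate}
\item[(a)] We have
\[
\nu_R(\HH)\leq C^k\exp\left(\frac{CN^2}{Ld}-c\min\Big(\frac{Ld}{Z^2},\frac dZ\Big)\right)\EE.
\]
Without the conditions on $z$, this holds with the minimum replaced by $0$.
\item[(b)] Suppose also that $k=O(1)$, $N=O(\sqrt d)$ and $Z^2=(1+\delta)d/j$ with $j\in\{1,2\}$. Suppose that $ns\geq(1-\delta)d$ and $\beta\geq bL$ on $\HH$, where $1\leq b\leq4$. Then $\nu_R(\HH)\leq n^{-jb/2+C\delta}\EE$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y=\omega(u)+\frac1n\sum c_ix_i$ with $u\in\HH$ and $c\in[0,\lambda]^k$. By convexity, $\|\sum c_ix_i\|_u\leq\lambda N$. Let $\tau\geq0$ and $\delta'\in(0,1]$. If $\lambda N+\tau Z\leq r(\delta')\,ns$, then Lemma \ref{slices}(c) gives
\[
n\varphi^*\Big(y-\frac\tau nz\Big)\leq ns(u)+k\lambda-\tau+(1+\delta')\frac{(\lambda N+\tau Z)^2}{2\beta\,ns}.
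\]
We use this to bound $e^{-ns(u)}$ in (\ref{fan}). The points $y-\tau z/n$ are distinct, and the translation preserves Lebesgue measure. Hence
\[
\nu_R(\HH)\leq\lambda^{-k}\sup_\HH\exp\left(k\lambda-\tau+(1+\delta')\frac{(\lambda N+\tau Z)^2}{2\beta\,ns}\right)\EE.
\]
For (a), note that $\beta\geq L/2$ by (\ref{hazard}). Take $\delta'=1$, $\lambda=c$, and $\tau=c\min(Ld/Z^2,d/Z)$ or $\tau=0$. For (b), take $\delta'=\delta$, $\lambda=1$ and $\tau=jbL$. This choice is allowed because $\tau Z=O(L\sqrt d)=o(d)$. As $N=o(\tau Z)$, the last term of the exponent is at most $(1+C\delta)\tau/2$.
\end{proof}

\subsection{Pairs of facets}\label{pairsec}

For facets $F,F'$ with vectors $u,u'$, put $\gamma=n\mu(H_u\cap H_{u'})$. For a set $\mathcal F$ of admissible facets, define
\[
\Theta_F(\mathcal F)=\sum_{R\subseteq F}\int_{\mathcal F}e^{\gamma}\,d\nu_R(F').
\]
This controls the expected volume of a second facet, given the first. Indeed, given $S$ and $S\cap S'$ of size $k$, there are at most $n^{d-k}/(d-k)!$ choices of $S'$. Also, for admissible facets, $n-2d-2$ further points all avoid $H_u\cup H_{u'}$ with probability at most
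\begin{equation}\label{avoid}
Ce^{-ns(u)-ns(u')+\gamma}.
\end{equation}

\begin{lemma}\label{pairs}
Let $F$ be admissible, and let $\mathcal F_\kappa$ be the set of admissible $F'$ with $\kappa(F')\leq\kappa$, where $0\leq\kappa\leq C_1d$. Then $\Theta_F(\mathcal F_\kappa)\leq Ce^{\eta\kappa}\EE$. Moreover, there is an absolute constant $k_0$ such that the terms with $\#R\geq k_0$ or $\gamma\geq1$ contribute at most $n^{-10}\EE$ to $\Theta_F(\mathcal F_0)$.
\end{lemma}

\begin{proof}
Write $k=\#R$, and let $\epsilon_0>0$ be a small absolute constant. All measures below are restricted to $\mathcal F_\kappa$. We begin with large overlaps, where crude bounds are enough and constants may depend on $\epsilon_0$.

Suppose $k\geq\epsilon_0d$. We have $[R]\leq(C_1d^{3/2}/k)^k\leq C^dd^{k/2}$. The points $nP_E\omega(u')$ lie in $C_1d\,P_EM_{C_1d/n}$. By (\ref{width}) and (F5), this set has volume at most $C^d(Ld)^{(d-k)/2}$. So (\ref{fan}) and (\ref{Elower}) bound the total mass of $\nu_R$ by $C^dL^{-k/2}\EE$.

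Suppose $\gamma\geq\epsilon_0d$. Then $H_u\cap H_{u'}$ has probability at least $\epsilon_0/C_1$ under both $\mu_u$ and $\mu_{u'}$. By the small ball bound in (F1), for every $\theta$,
\[
\int\ip\theta x^2d\mu_{u'}\leq C\int_{H_u}\ip\theta x^2d\mu_{u'}\leq C\int\ip\theta x^2d\mu_u.
\]
Since $\int|x|^2d\mu_u\leq Cd$ and $\sum|x_i|\leq C_1d^{3/2}$, the set of all $n\omega(u')+\sum c_ix_i$ with $c\in[0,1]^k$ has $W\leq Cd^{3/2}$. So (F5), (\ref{fan}) and (\ref{Elower}) give $\nu_R(\gamma\geq\epsilon_0d)\leq C^dL^{-d/2}\EE$.

There are $2^d$ choices of $R$, we have $\gamma\leq C_1d$, and $L\to\infty$. Hence these two cases contribute at most $e^{-d}\EE$.

Now let $k<\epsilon_0d$ and $\gamma<\epsilon_0d$. From here on, constants do not depend on $\epsilon_0$. We apply Lemma \ref{translate}(a) with $N=C_0\sqrt{kd}+\kappa$, in two ways. First, if $k\geq\max(1,\kappa^2/d)$, let $z$ be the average of $R$, so that $Z\leq C\sqrt{d/k}$. Otherwise use no $z$. This gives
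\begin{equation}\label{first}
\nu_R(\mathcal F_\kappa)\leq C^ke^{C\kappa/L-a_k}\EE,
\end{equation}
where $a_k=c\min(kL,\sqrt{kd})$ if $k\geq\kappa^2/d$, and $a_k=0$ otherwise.

Second, let $1\leq g\leq\epsilon_0d$, and put $\rho=g/(C_1d)$ and $p=\log(1/\rho)\leq2\log d$. Let $z$ be the average of $j=\lfloor c'd/p^2\rfloor$ independent points from $\mu_u$, where $c'$ is a small constant. If $\gamma\geq g$, all $j$ points lie in $H_{u'}$ with probability at least $\rho^j$. Given this event, they are independent, and their common law is at most $\mu_{u'}/\rho$. By H\"older's inequality with exponent $p$, Lemma \ref{slices}(a), (F1) and (F2), this law has mean of $\|\cdot\|_{u'}$-norm at most $Cp$, and $\|x\|_{u'}^2$ has mean at most $Cd$ under it. So the conditional mean of $\|z\|_{u'}^2$ is at most $Cp^2+Cd/j\leq Cd/j$.

Thus for each $u'$ with $\gamma\geq g$, the hypotheses on $z$ hold with $Z^2=Cd/j$, with probability at least $\rho^j/2$. We apply Lemma \ref{translate}(a) for each $z$ and then average over $z$. Since $\sqrt{dj}\leq Lj$ and $jp\leq\sqrt{c'}\sqrt{dj}$, we obtain for small $c'$
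\begin{equation}\label{second}
\nu_R(\gamma\geq g)\leq C^ke^{C\kappa/L-b_g}\EE,\qquad b_g=\frac{cd}{\log(C_1d/g)}.
\end{equation}

For $\gamma<1$ we use (\ref{first}). For $g\leq\gamma<g+1$ we use the geometric mean of (\ref{first}) and (\ref{second}). If $\epsilon_0$ is small, then $g\leq b_g/4$, and so
\[
\sum_{1\leq g\leq\epsilon_0d}e^{g+1-b_g/2}\leq e^{-cd/\log d},
\]
which is negligible. It remains to sum $\binom dkC^ke^{-a_k/2}$ over $k<\epsilon_0d$. Note that $\binom dkC^k\leq e^{k\log(Cd/k)}$. If $k\geq\kappa^2/d$, this is at most $e^{a_k/4}$, for small $\epsilon_0$. If $k<\kappa^2/d$, then $k\leq\sqrt{kd}<\kappa$, and it is at most $e^{\eta\kappa/3}$, for small $\epsilon_0$. The whole sum is thus at most $Ce^{\eta\kappa/2}$. When $\kappa=0$, the terms with $k\geq k_0$ sum to at most $d(n^{-ck_0}+e^{-c\sqrt d})$. Both claims follow.
\end{proof}

\subsection{Proofs of Lemmas \ref{trunc}, \ref{diff} and \ref{lower}}

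\begin{proof}[Proof of Lemma \ref{trunc}]
We first bound $\tilde V=|\conv(B,X_1,\ldots,X_n)|\geq V^0$. By (F5), the hull of $B$ and the points with $|X_i|\leq2\sqrt d$ has volume at most $(CL/d)^{d/2}$. Adding a point $x$ to a convex body containing $B$ multiplies its volume by at most $1+|x|$. By (F3), $\E[(1+|X|)^4;|X|>2\sqrt d]\leq1/n$. So by (\ref{Elower}),
\begin{equation}\label{fourth}
\|\tilde V\|_4\leq C^d\EE,
\end{equation}
with $C$ independent of $C_1$.

If $V\neq V^0$, then all the points lie on one side of a hyperplane through $0$ and $d-1$ of them. This has probability at most $2n^d(1-1/e)^{n-d}\leq e^{-n/3}$. So $\|V-V^0\|_2/\EE$ is negligible.

Write $V^0-V'=V_1+V_2$, where $V_1$ comes from the facets which are not admissible. Since $\binom nd(1-s)^{n-d}\leq e^d\frac{n^d}{d!}e^{-ns}$, Lemma \ref{regular} gives $\E V_1\leq e^{d-C_*d}\EE$. Also $\E V_1^2\leq(\E V_1)^{2/3}(\E\tilde V^4)^{1/3}$. By (\ref{fourth}), we may fix $C_*$, and with it $C_1$, so that $\|V_1\|_2\leq e^{-d}\EE$.

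Expand $V_2^2$ as a sum over pairs $F,F'$. At the cost of a factor $2$, we may assume $\kappa(F')\leq\kappa(F)$. By (\ref{avoid}) and Lemma \ref{pairs},
\[
\E V_2^2\leq C\int\Theta_F(\mathcal F_{\kappa(F)})\,d\nu(F)\leq C\EE\int e^{\eta\kappa(F)}\,d\nu(F),
\]
where $F$ ranges over admissible facets which are not regular. By Lemma \ref{regular}, this is a negligible multiple of $\EE^2$.

Finally, $\binom nd(1-s)^{n-d}\sim\frac{n^d}{d!}e^{-ns}$ on admissible facets. So $\E V'\sim\nu(\text{regular})\sim\EE$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{diff}]
Let $j\in\{1,2\}$. Differencing each term of $V'$ gives $|D_1\cdots D_jV'|\leq\sum_TY_T$, where $T\subseteq\{1,\ldots,j\}$ and
\[
Y_T=\sum_Sv(X_S)\prod_{i\leq j,\ i\notin S}\mathbf 1(X_i\in H_S)\prod_{i>j,\ i\notin S}\mathbf 1(X_i\notin H_S).
\]
Here $S$ ranges over sets with $S\cap\{1,\ldots,j\}=T$ and $X_S$ regular. Let $z$ be the average of $X_1,\ldots,X_j$. Each nonzero term has $\ip uz\geq1$, where $u=u_{X_S}$. Split $Y_T=Y_T^g+Y_T^b$, putting a term in $Y_T^g$ if $\|z\|_u^2\leq(1+\delta)d/j$.

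There are at most $(d/n)^{\#T}n^d/d!$ choices of $S$, and $s(u)\leq C_1d/n$. So the intensity of $(X_S,X_1,\ldots,X_j)$ in $Y_T$ is at most $C(d/n)^j$ times the following measure: take $F$ from $\nu$, let the points indexed by $T$ be vertices of $F$, and take the others independently from $\mu_u$. This measure has mass $\EE$. By (\ref{vertices}), Cauchy--Schwarz and Lemma \ref{det}(b), the part belonging to $Y_T^b$ has mass a negligible multiple of $\EE$.

Let $j=1$. Both $\E[Y_T^g\mid X_1=x]$ and $\E[Y_T^b\mid X_1=x]$ are bounded by $C$ times the $\nu_R$-measure of the relevant regular facets, where $R$ is empty or $(x)$. Lemma \ref{translate}(b), with $b=2-\delta$, bounds the first by $n^{-1+C\delta}\EE$. Lemma \ref{translate}(a) bounds the second by $C\EE$, and its mean is a negligible multiple of $\EE$. This proves the first estimate.

Let $j=2$. Expand $(Y_T^g)^2$ as a sum over pairs $S,S'$, and condition on $X_S=F$, $X_1$ and $X_2$. By (\ref{avoid}),
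\[
\E(Y_T^g)^2\leq C(d/n)^2\EE\,\sup_{F,z}\Theta_F(\mathcal F^z).
\]
Here $\mathcal F^z$ is the set of regular $F'$ with $\ip{u'}z\geq1$ and $\|z\|_{u'}^2\leq(1+\delta)d/2$. By Lemma \ref{pairs}, the terms with $\#R\geq k_0$ or $\gamma\geq1$ contribute at most $n^{-10}\EE$. There are at most $d^{k_0}$ sets $R$ with $\#R<k_0$, and by Lemma \ref{translate}(b) each contributes at most $n^{-2+C\delta}\EE$ on $\{\gamma<1\}$. Hence $\E(Y_T^g)^2\leq n^{-4+C\delta}\EE^2$. In the same way, $\E(Y_T^b)^2$ is at most a negligible multiple of $\EE\sup_F\Theta_F(\mathcal F_0)\leq C\EE^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lower}]
Let $P'=\conv(X_2,\ldots,X_n)$ and $\psi(x)=\E|\conv(x,P')\setminus P'|$. The Hoeffding decomposition gives $\Var V\geq n\Var\psi(X)$. The volume added by $x$ is a sum of pyramids over the facets of $P'$ which $x$ sees. So $\psi$ is convex, and
\begin{equation}\label{psi}
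\psi(x)\geq c\int_{ns\leq C_1d}(\ip ux-1)_+\,d\nu.
\end{equation}
As in the proof of Lemma \ref{trunc}, $\psi(0)/\EE$ is negligible.

Let $\HH$ be the set of $u$ with $(1-\delta)d\leq ns\leq C_1d$ and $\beta\geq4L$. For each $x$, Lemma \ref{translate}(b) shows that the $u\in\HH$ with $x\in H_u$ and $\|x\|_u^2\leq(1+\delta)d$ have measure at most $n^{-2+C\delta}\EE$. Integrating over $x$ and using Lemma \ref{det}(b), we get $\frac d{4n}\nu(\HH)\leq n^{-2+C\delta}\EE$. So the regular facets with $\beta\leq4L$ carry at least half of $\nu$. By (\ref{psi}) and Lemma \ref{slices}(a),
\[
\E\psi(X)\geq\frac{cd}{nL}\EE.
\]

Put $\lambda=1-1/d$. By convexity, $\E\psi(X)-\E\psi(\lambda X)\geq(\E\psi(X)-\psi(0))/d$. If $f$ is the density of $\mu$, then $f(0)\geq e^{-d}\sup f$ gives $f(x/\lambda)\leq ef(x)$. So the law of $\lambda X$ is at most $C\mu$, and
\[
\frac{c\,\EE}{nL}\leq\E|\psi(\lambda X)-\E\psi(X)|\leq C\sqrt{\Var\psi(X)}.\qedhere
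\]
\end{proof}

\subsection{Proof of Theorem \ref{cone}}\label{conesec}

\begin{proof}
We now assume $d/L=o(L)$ and $L=o(d)$. Lemma \ref{formula}, (\ref{nest}) and (\ref{psi}) remain valid, as they need only that $\mu$ is centered and that $d^2/n\to0$.

Up to translation, a uniform point of the cone is $(T,(1-T/d)Y)$. Here $T$ has density $(1-T/d)^{d-1}$ on $[0,d]$, and $Y$ is independent of $T$ and uniform in the ball of radius $\sqrt{d+1}$ in $\R^{d-1}$. The tail $\bar F(y)=P(Y_1>y)$ is at most $e^{-y^2/2}$ for $y\geq0$. If $y\to\infty$ and $y^2=o(d)$, then $\bar F(y)=e^{-(1+o(1))y^2/2}$, and the hazard rate $m(y)=-\bar F'(y)/\bar F(y)$ is $(1+o(1))y$.

Let $p=d/n$ and $M=M_p$. By (\ref{nest}), $|M_{k/n}|\leq(d/k)^{2d/L}|M|$ for $1\leq k\leq d$. Summing over the layers $k-1\leq n\varphi^*<k$, as in Lemma \ref{regular}, we find
\[
\E V\leq\E V^0\leq Cd\,e^{2d/L}|M|=n^{o(1)}|M|.
\]

Fix a large $D$. The body $M$ contains the centroid of the cap of mass $p$ at the apex, where $T\geq(1-o(1))L$. Contracting $M$ toward this point by the factor $1-2(D+1)/L$ shows that $|M\cap\{T\geq D+1\}|\geq e^{-CDd/L}|M|$. On the other hand, $|\frac p2M_{p/2}|\leq2^{-d}e^{Cd/L}|pM|$. Let $\HH$ be the set of $u$ with $p/2\leq s(u)\leq p$ and $\int T\,d\mu_u\geq D$. By Lemma \ref{formula},
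\begin{equation}\label{spike}
\nu(\HH)\geq n^{-o(1)}\E V.
\end{equation}

Let $u\in\HH$. Outside a null set, after a rotation we have $H_u=\{\alpha T+(1-T/d)Y_1>h\}$, with $h>\alpha\E T$. Put $L'=L+2$. Since $s(u)\geq p/2$, there is $T_0\geq0$ with $T_0+\frac12(h-\alpha T_0)_+^2\leq L'$. Thus
\begin{equation}\label{hbound}
h\leq\alpha T_0+\sqrt{2(L'-T_0)}.
\end{equation}

We claim that $\alpha\geq(1-2/D)/t$. We may assume $\alpha\leq1/\sqrt{2L'}$, and then $h\leq\sqrt{2L'}$ by (\ref{hbound}). Under $\mu_u$, the variable $T$ is log-concave with mean at least $D$. So the logarithmic derivative of its density at $0$ is at least $-1/D$; that is,
\[
m(h)(\alpha-h/d)\geq1-1/d-1/D.
\]
Together with $h>\alpha\E T$, this forces $\alpha,h>0$. Since $m(h)\leq(1+o(1))t$, the claim follows.

By (\ref{hbound}), $h-\alpha L'\leq\max_{y\geq0}(\sqrt{2y}-\alpha y)=1/(2\alpha)$. Consider the event that $L'+1\leq T\leq L'+2$ and $(1-T/d)Y_1\geq1/(2\alpha)$. By the claim, it has probability at least $n^{-5/4-C/D}$. On it, $\ip uX-1\geq\alpha/h\geq c/L$. So (\ref{psi}) and (\ref{spike}) give
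\[
\E[\psi(X);T\geq L']\geq n^{-5/4-C/D}\E V.
\]
We have $P(T\geq L')\leq1/n$. By Carath\'eodory's theorem, $\E\psi(X)\leq(d+1)\E V/n$. So the covariance of $\psi(X)$ and $\mathbf 1(T\geq L')$ is at least $n^{-5/4-C/D}\E V$. By Cauchy--Schwarz,
\[
\Var V\geq n\Var\psi(X)\geq n^{-1/2-C/D}(\E V)^2.
\]
Letting $D\to\infty$ finishes the proof.
\end{proof}

\end{document}
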